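# A dimension-free weak type (1,1) inequality for the lacunary Hardy–Littlewood maximal function

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the centred maximal function over Euclidean balls with dyadic radii is of weak type (1,1), with a constant independent of the dimension. This settles the lacunary case of a problem of Stein and Strömberg. The same holds for all sets of radii of finite lacunary order. We also determine, up to an absolute factor, the best weak type constant valid for all symmetric Markov semigroups along any prescribed set of times. The proof combines a block-length estimate for exceedance counts with a nonlinear entropy for ball averages.

## 1. Introduction

For $f\in L^1(\mathbb R^n)$ and $R\subset(0,\infty)$, put
$$A_rf(x)=\frac1{|B(x,r)|}\int_{B(x,r)}f,\qquad M_Rf=\sup_{r\in R}A_r|f|,$$
where $B(x,r)$ is the Euclidean ball. Let $C_n(R)$ be the least constant such that
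$$\lambda\,|\{M_Rf>\lambda\}|\le C_n(R)\,\|f\|_1$$
for all $f$ and all $\lambda>0$. Write $C_n=C_n((0,\infty))$.

### Previous results

Stein and Strömberg [15] proved $C_n=O(n)$ and asked whether $C_n$ is bounded. Spector and Stockdale [13] obtained $O(\sqrt n\log n)$. The best current bound is $C_n=O(\log\log n)$, due to Wang, Yu, Zhang, Zhang and Zhao [17].

For the lacunary operator $M_{2^{\mathbb Z}}$, dimension-free $L^p$ bounds for $p>1$ hold in every normed space (Bourgain [3], Carbery [4]). At $p=1$, Menárguez and Soria [7] proved the bound $O(\log n)$. Naor and Tao [8] extended this to Ahlfors–David $n$-regular metric spaces. They also showed that it is sharp in that class, even when dimension-free $L^p$ bounds hold for every $p>1$.

To our knowledge, the best previous bound for $C_n(2^{\mathbb Z})$ is the $O(\log\log n)$ implied by [17].

### New results

We use a version of the lacunary order of Sjögren and Sjölin [12]; see also Bateman [1]. The *shells* with centre $b\in\mathbb R$ and unit $c>0$ are the intervals
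$$\{t:\ c2^k\le \pm(t-b)<c2^{k+1}\},\qquad k\in\mathbb Z .$$

**Definition.** A finite set $T\subset\mathbb R$ has order $0$ if it has at most one point. It has order at most $L+1$ if, for some centre and unit, its intersection with every shell has order at most $L$. We write $\operatorname{ord}T$ for the least possible order. For infinite $T$, we take the supremum over finite subsets.

**Theorem 1.** *There is an absolute constant $C$ such that, for every $n\ge1$ and every $R\subset(0,\infty)$,*
$$C_n(R)\le C\,\bigl(1+\operatorname{ord}\{r^2:r\in R\}\bigr).$$
*If each interval $[2^k,2^{k+1})$ contains at most $N$ points of $R$, then $C_n(R)\le C(2+\log_2N)$. In particular,*
$$\sup_{n\ge1}C_n(2^{\mathbb Z})<\infty .$$

The theorem also gives dimension-free bounds for some sets with infinitely many radii in each dyadic interval. One example is $\{2^k(1+2^{-j}):k\in\mathbb Z,\ j\ge2\}$.

By a *symmetric Markov semigroup* we mean a strongly continuous semigroup $(H_t)$ of self-adjoint contractions on $L^2(X,\mu)$, given by Markov kernels on a standard $\sigma$-finite measure space. Maximal inequalities hold for $p>1$ (Rota [11], Stein [14]). The endpoint $p=1$ is known to fail for iterates of self-adjoint Markov operators (Ornstein [9]; see also Tao [16]).

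For a countable set $T\subset(0,\infty)$, let $W(T)$ be the least constant such that
$$\lambda\,\mu\Bigl\{\sup_{t\in T}H_t|f|>\lambda\Bigr\}\le W(T)\|f\|_1$$
for every symmetric Markov semigroup, every $f$ and every $\lambda>0$.

**Theorem 2.** *For every countable $T\subset(0,\infty)$,*
$$\tfrac1{72}\operatorname{ord}T\ \le\ W(T)\ \le\ 1+30\operatorname{ord}T .$$

Bogachev asked whether the Ornstein–Uhlenbeck semigroup on an infinite-dimensional Gaussian space satisfies $H_tf\to f$ almost everywhere as $t\to0$, for every $f\in L^1$; see [17, §1]. Theorem 2 and the density of cylindrical polynomials give this convergence along every sequence $t_k\to0$ of finite order, such as $t_k=2^{-k}$.

We do not settle the Stein–Strömberg problem for the set of all radii, and we do not improve [17] for that set. The lower bound in Theorem 2 shows that general semigroup arguments cannot remove the dependence on the order.

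### Method

Hall and Jin [6] studied the number $N$ of exceedances of a level by a strongly dependent sequence. Their key observation is that $N$ behaves as though the data came in blocks, with one effective observation per block. The block length appears as the ratio of the variance of $N$ to its mean [6, Theorem 3.1].

We bound a similar ratio for exceedances along a Markov path. Split the level set $E$ of the maximal function into disjoint pieces $E_t$, and let $N$ count the times $t\in T$ at which the path lies in $E_t$. The mean of $N$ is the measure of $E$. In §2 we show that the block length $\mathbb EN^2/\mathbb EN$ is at most $1+30\operatorname{ord}T$. Hence the measure of $E$ is at most this factor times the measure of $\{N>0\}$, which a martingale argument controls. Deducing hitting estimates from second moments is classical; see [2].

Ball averages do not form a semigroup, and dominating them pointwise by the heat semigroup costs a factor $\sqrt n$ [13]. In §3 we instead show that a truncation of the ball averages solves a heat equation whose errors have dimension-free size.

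Throughout, $\lesssim$ denotes inequality up to an absolute constant. We use the following immediate properties of the order. It is invariant under affine changes of variable, and it does not increase on passing to a subset. Also, for every $b$,
$$\operatorname{ord}T\le1+\max\bigl\{\operatorname{ord}(T\cap(-\infty,b)),\ \operatorname{ord}(T\cap(b,\infty))\bigr\}.\tag{1}$$
Taking $b$ to be a median shows that a set of $N$ points has order at most $\log_2N$. So the second assertion of Theorem 1 follows from the first, using the shells with centre $0$ and unit $1$.

## 2. The block length

Let $(H_t)$ be a symmetric Markov semigroup. We use the Rota–Stein inequality [11; 14, Ch. IV]: for every finite $S\subset[0,\infty)$,
$$\Bigl\|\max_{t\in S}H_t|g|\Bigr\|_2\le2\|g\|_2 .\tag{2}$$

Let $T$ be finite, and let $(E_t)_{t\in T}$ be disjoint sets of finite measure. Write $w_t=\mathbf 1_{E_t}$. For $I,J\subset T$, put
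$$\mu_I=\sum_{t\in I}\mu(E_t),\qquad \mathcal E(I,J)=\sum_{s\in I}\sum_{t\in J}\langle w_s,H_{|t-s|}w_t\rangle .$$

**Lemma 3.** $\mathcal E(T,T)\le(1+30\operatorname{ord}T)\,\mu_T$.

*Proof.* For any numbers $\sigma_t\ge0$,
$$\Bigl\|\sum_{t\in I}H_{\sigma_t}w_t\Bigr\|_2\le2\mu_I^{1/2}.\tag{3}$$
Indeed, by symmetry and disjointness, the pairing of this sum with $g$ is at most the integral of $\max_tH_{\sigma_t}|g|$ over $\bigcup_{t\in I}E_t$. Now apply (2).

Suppose that $I\subset(-\infty,b]$ and $J\subset[b,\infty)$. Writing $H_{t-s}=H_{b-s}H_{t-b}$ and using (3) twice gives
$$\mathcal E(I,J)\le4(\mu_I\mu_J)^{1/2}.\tag{4}$$

We induct on $L=\operatorname{ord}T$. The case $L=0$ is trivial. Let $L\ge1$, and choose shells each of which meets $T$ in a set of order at most $L-1$. Only differences of times enter $\mathcal E$, so after translating and rescaling time we may take the centre to be $0$ and the unit to be $1$.

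By induction, pairs of times in the same shell, together with the pair $(0,0)$, contribute at most $(1+30(L-1))\mu_T$. It remains to show that the other pairs $s<t$ contribute at most $15\mu_T$.

*Pairs on different sides of the centre.* By (4), the pairs $s<0\le t$ contribute at most $2\mu_T$. So do the pairs $s=0<t$.

For the remaining pairs, consider the positive side $T^+=T\cap(0,\infty)$, and put $T_k=T\cap[2^k,2^{k+1})$.

*Adjacent shells.* By (4) and Cauchy–Schwarz,
$$\sum_k\mathcal E(T_k,T_{k+1})\le4\mu_{T^+}.$$

*Distant shells.* Define the nonnegative functions
$$\alpha_k=\sum_{s\in T_k}H_{2^{k+1}-s}w_s,\qquad \beta_l=\sum_{t\in T_l}H_{t-2^l}w_t .$$
For $l\ge k+2$ we have
$$\mathcal E(T_k,T_l)=\langle\alpha_k,H_{2^l-2^{k+1}}\beta_l\rangle .$$
By the spectral theorem,
$$\|H_{2^l-2^{k+1}}-H_{2^l}\|_{2\to2}\le\sup_{\xi\ge0}2^{k+1}\xi\,e^{-2^{l-1}\xi}=\frac{2^{k-l+2}}{e}.$$
By (3), replacing $H_{2^l-2^{k+1}}$ by $H_{2^l}$ in all these terms causes a total error of at most
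$$\sum_{d\ge2}\frac{2^{2-d}}e\sum_k4(\mu_{T_k}\mu_{T_{k+d}})^{1/2}\le\frac8e\,\mu_{T^+}\le3\mu_{T^+}.$$
After the replacement, positivity allows us to drop the restriction $l\ge k+2$. Then (3) gives
$$\sum_{k,l}\langle\alpha_k,H_{2^l}\beta_l\rangle=\Bigl\langle\sum_k\alpha_k,\ \sum_{t\in T^+}H_tw_t\Bigr\rangle\le4\mu_{T^+}.$$

Thus the positive side contributes at most $11\mu_{T^+}$. The negative side is handled by reflection. The total is at most $(2+2+11)\mu_T=15\mu_T$. ∎

**Proposition 4.** *Let $T$ be finite. Let $(v_t)_{t\in T}$ be nonnegative functions with $\|v_t\|_1\le K$ and $v_t\ge H_{t-s}v_s$ for $s<t$. Then*
$$\lambda\,\mu\Bigl\{\max_{t\in T}v_t>\lambda\Bigr\}\le(1+30\operatorname{ord}T)\,K .$$

*Proof.* Write $T=\{t_1<\dots<t_q\}$. Split $E=\{\max_tv_t>\lambda\}$, which has finite measure, into disjoint sets $E_t\subset\{v_t>\lambda\}$.

Let $\mathbb P$ be the $\sigma$-finite law of the stationary reversible Markov chain $(X_t)_{t\in T}$, with marginals $\mu$ and transition operators $H_{t_{j+1}-t_j}$. Put $N=\sum_tw_t(X_t)$. Then
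$$\mathbb EN=\mu(E),\qquad \mathbb EN^2=\mathcal E(T,T).$$

Let $h_j(x)$ be the conditional probability, given $X_{t_j}=x$, that $X_{t_i}\in E_{t_i}$ for some $i\le j$. By reversibility,
$$h_1=w_{t_1},\qquad h_j=w_{t_j}+(1-w_{t_j})H_{t_j-t_{j-1}}h_{j-1}.$$
Induction on $j$ gives $\lambda h_j\le v_{t_j}$. Hence
$$\mathbb P(N>0)=\int h_q\,d\mu\le K/\lambda .$$
By Cauchy–Schwarz and Lemma 3,
$$\mu(E)^2\le\mathbb P(N>0)\,\mathbb EN^2\le\frac K\lambda(1+30\operatorname{ord}T)\,\mu(E).\qquad∎$$

Taking $v_t=H_t|f|$ and exhausting $T$ by finite sets proves the upper bound in Theorem 2.

## 3. Ball averages and the heat equation

Fix $0\le f\in C_c^\infty(\mathbb R^n)$. Put
$$m=\frac{n+2}2,\qquad t=\frac{r^2}{4m},\qquad D=\frac tm\,\partial_t=\frac r{2m}\,\partial_r .$$
With $B_1$ the unit ball, define the average and its flux by
$$a(t,x)=A_rf(x),\qquad F(t,x)=\frac{2m}{r\,|B_1|}\int_{B_1}z\,f(x-rz)\,dz .$$
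Both extend to smooth even functions of $r$, so they are smooth on $[0,\infty)\times\mathbb R^n$. They have compact support in $x$, uniformly for bounded $t$. This justifies the integrations by parts below.

**Lemma 5.** *We have*
$$\partial_ta=-\operatorname{div}F,\qquad \nabla a=-F-DF,\qquad Da\ge-\Bigl(1-\frac1m\Bigr)a .\tag{5}$$

*Proof.* For the first identity, differentiate $a=|B_1|^{-1}\int_{B_1}f(x-rz)\,dz$ and use $\partial_t=(2m/r)\partial_r$.

For the second, write
$$r^{2m}F=\frac{2m}{|B_1|}\int_{|y|<r}y\,f(x-y)\,dy .$$
Differentiating in $r$ and applying the divergence theorem gives
$$2m\,r^{n+1}(F+DF)=\frac{2m}{|B_1|}\int_{|y|=r}y\,f(x-y)\,d\sigma(y)=-2m\,r^{n+1}\nabla a .$$

Finally, $r^na$ is nondecreasing in $r$, and $n/(2m)=1-1/m$. ∎

The two identities in (5) are a first-order form of the classical Euler–Poisson–Darboux equation, a damped wave equation. We use a concave entropy with a quadratic flux correction, a device familiar from hyperbolic relaxation systems [5]. Differentiating the correction produces a cubic term, which the inequality in (5) controls.

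**Lemma 6.** *We have*
$$\int_0^\infty\!\!\int_{\mathbb R^n}\mathbf 1_{\{a\le1\}}\,(1+|Da|)\,|F|^2\,dx\,dt\le80\|f\|_1 .\tag{6}$$

*Proof.* For $u\ge0$ let
$$\varphi(u)=4(\sqrt{1+u}-1),\qquad \omega(u)=-\varphi''(u)=(1+u)^{-3/2}.$$
Then $0\le\varphi(u)\le2u$, $\omega'<0$, and $u|\omega'(u)|\le\frac32\omega(u)$. Below, $\omega$ and $\omega'$ are evaluated at $a$. Define
$$\Phi(t)=\int\Bigl(\varphi(a)-\frac t{2m}\,\omega\,|F|^2\Bigr)dx .$$
By (5),
$$\frac d{dt}\int\varphi(a)=-\int\omega\,\nabla a\cdot F=\int\omega|F|^2+\frac12\int\omega\,D|F|^2 .$$
Also,
$$\frac d{dt}\int\frac t{2m}\,\omega|F|^2=\frac1{2m}\int\omega|F|^2+\frac12\int\omega'\,(Da)\,|F|^2+\frac12\int\omega\,D|F|^2 .$$
Subtracting,
$$\Phi'(t)=\int\Bigl[\Bigl(1-\frac1{2m}\Bigr)\omega+\frac12|\omega'|\,Da\Bigr]|F|^2\,dx .$$

Put $\rho=Da+(1-1/m)a$, which is nonnegative by (5). The bracket is at least
$$\Bigl[1-\frac1{2m}-\frac34\Bigl(1-\frac1m\Bigr)\Bigr]\omega+\frac12|\omega'|\rho\ \ge\ \frac14\omega+\frac12|\omega'|\rho .$$
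Since $|Da|\le\rho+a$, we also have
$$\omega+|\omega'||Da|\le\frac52\omega+|\omega'|\rho\le10\Bigl(\frac14\omega+\frac12|\omega'|\rho\Bigr).$$
Now $\Phi(0)\ge0$ and $\Phi(t)\le2\int a=2\|f\|_1$. Therefore
$$\int_0^\infty\!\!\int(\omega+|\omega'||Da|)\,|F|^2\,dx\,dt\le20\|f\|_1 .$$
On $\{a\le1\}$ both $\omega$ and $|\omega'|$ are at least $1/4$. This gives (6). ∎

**Proposition 7.** *There are smooth functions $u,\kappa$ and a smooth vector field $G$ on $[0,\infty)\times\mathbb R^n$, compactly supported in $x$ for bounded $t$, such that:*

1. *$u(t,x)=1$ whenever $a(t,x)>1$;*
2. *$\partial_tu-\Delta u=\operatorname{div}G+\kappa$;*
3. *$u\ge0$, and $\|u(0,\cdot)\|_1+\|\kappa\|_{L^1(dt\,dx)}+\|G\|_{L^2(dt\,dx)}^2\lesssim\|f\|_1$.*

*Proof.* Fix a smooth function $\chi:[0,\infty)\to[0,1]$ with $\chi=0$ on $[0,1/6]$ and $\chi=1$ on $[1/3,\infty)$. Fix $0\le\eta\in C_c^\infty(0,1)$ with $\int\eta=1$. Neither depends on $n$.

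For $\zeta\in C_c^\infty(0,1)$ write
$$[h]_\zeta(t,x)=\int_0^1\zeta(\sigma)\,h(te^{\sigma/m},x)\,d\sigma .$$
Integration by parts in $\sigma$, the chain rule and Minkowski's inequality give, respectively,
$$[Dh]_\zeta=-[h]_{\zeta'},\qquad \partial_t[h]_\zeta=[\partial_th]_{\tilde\zeta},\qquad \|[h]_\zeta\|_{L^p(dt\,dx)}\le\|\zeta\|_1\|h\|_{L^p(dt\,dx)},\tag{7}$$
where $\tilde\zeta(\sigma)=e^{\sigma/m}\zeta(\sigma)$. Since $m\ge1$, the functions $\tilde\eta$ and $\tilde\eta'$ are bounded independently of $n$.

Set $u=[\chi(a)]_\eta$. By (5), $Da\ge-a$. So if $a(t,x)>1$, then $a(te^{\sigma/m},x)>1/e>1/3$ for all $\sigma\in[0,1]$. This proves property 1. Also $u(0,\cdot)=\chi(f)\le6f$.

Below, the derivatives of $\chi$ are evaluated at $a$. They are bounded and vanish where $a\ge1/3$.

*Time derivative.* By (5),
$$\begin{aligned}\partial_t\chi(a)&=-\operatorname{div}(\chi'F)+\chi''\,\nabla a\cdot F\\&=-\operatorname{div}(\chi'F)-\chi''|F|^2-\tfrac12D(\chi''|F|^2)+\tfrac12\chi'''\,(Da)\,|F|^2 .\end{aligned}$$
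Hence $\partial_tu=-\operatorname{div}V+\kappa$, where
$$V=[\chi'F]_{\tilde\eta},\qquad \kappa=\bigl[(\tfrac12\chi'''Da-\chi'')|F|^2\bigr]_{\tilde\eta}+\tfrac12\bigl[\chi''|F|^2\bigr]_{\tilde\eta'} .$$
By (6) and (7), $\|V\|_2^2+\|\kappa\|_1\lesssim\|f\|_1$.

*Gradient.* By (5),
$$\nabla\chi(a)=-\chi'F-D(\chi'F)+\chi''\,(Da)\,F ,$$
and so
$$\nabla u=[\chi'F]_{\eta'-\eta}+[\chi''(Da)F]_\eta .$$
By (6) and (7), the first term has squared $L^2$ norm $\lesssim\|f\|_1$. For the second, Cauchy–Schwarz gives
$$\bigl|[\chi''(Da)F]_\eta\bigr|^2\le\bigl[|\chi''||Da|\bigr]_\eta\cdot\bigl[|\chi''||Da||F|^2\bigr]_\eta .\tag{8}$$

We claim that the first factor in (8) is bounded pointwise. Fix $(t,x)$, and put $g(\sigma)=\min\{a(te^{\sigma/m},x),1\}$. This function is Lipschitz, takes values in $[0,1]$, and satisfies $g'\ge-1$ almost everywhere. Therefore
$$\bigl[|\chi''||Da|\bigr]_\eta\lesssim\int_0^1|g'|=g(1)-g(0)+2\int_0^1(g')_-\le3 .$$
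The second factor in (8) has integral $\lesssim\|f\|_1$, by (6) and (7). Hence $\|\nabla u\|_2^2\lesssim\|f\|_1$.

Taking $G=-V-\nabla u$ gives properties 2 and 3. ∎

## 4. Proof of Theorem 1

The averages $A_r|f|(x)$ are continuous in $r$. By monotone convergence, we may therefore assume that $R$ is finite. Then $M_R$ is continuous on $L^1$, so we may assume that $0\le f\in C_c^\infty$. By homogeneity, take $\lambda=1$.

Let
$$T=\{r^2/(4m):r\in R\},\qquad \ell=1+30\operatorname{ord}T,\qquad H_t=e^{t\Delta}.$$
By Proposition 7 and Duhamel's formula, $u(t,\cdot)\le v_t+Z_t$, where
$$v_t=H_tu(0,\cdot)+\int_0^tH_{t-s}|\kappa(s,\cdot)|\,ds,\qquad Z_t=\int_0^tH_{t-s}\operatorname{div}G(s,\cdot)\,ds .$$
Since $u=1$ wherever $a>1$,
$$\{M_Rf>1\}\subset\Bigl\{\max_{t\in T}v_t>\tfrac13\Bigr\}\cup\Bigl\{\max_{t\in T}Z_t>\tfrac13\Bigr\}.\tag{9}$$

We have $v_t\ge H_{t-s}v_s$ for $s<t$, and $\|v_t\|_1\lesssim\|f\|_1$. By Proposition 4, the first set on the right of (9) has measure $\lesssim\ell\|f\|_1$.

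Call the second set $E$. It has finite measure, because each $Z_t$ is in $L^2$. Split it into disjoint sets $E_t\subset\{Z_t>1/3\}$, with indicators $w_t$. For $s\in\mathbb R$ put
$$U_s=\sum_{t\in T,\ t>s}H_{t-s}w_t .$$
For $\xi>0$,
$$\int_{-\infty}^{\min(t,t')}\xi\,e^{-\xi(t+t'-2s)}\,ds=\tfrac12e^{-\xi|t-t'|}.$$
Plancherel's theorem and Lemma 3 therefore give
$$\int_{\mathbb R}\|\nabla U_s\|_2^2\,ds=\tfrac12\mathcal E(T,T)\le\tfrac12\ell\,|E| .$$
Consequently
$$\tfrac13|E|\le\sum_{t\in T}\langle Z_t,w_t\rangle=-\int_0^\infty\langle G(s,\cdot),\nabla U_s\rangle\,ds\le\|G\|_2\bigl(\tfrac12\ell\,|E|\bigr)^{1/2}.$$
Thus $|E|\le\frac92\ell\|G\|_2^2\lesssim\ell\|f\|_1$. Together with (9), this proves Theorem 1. ∎

## 5. The lower bound in Theorem 2

We may assume that $T$ is finite and has at least two points. We first find a well-separated binary tree inside $T$, and then build a reversible chain on its leaves. The idea of hiding mass and releasing it at prescribed times comes from Ornstein [9] and Tao [16]. The relation between lacunary order and binary subtrees parallels Bateman's splitting number [1].

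### Finding a tree

A *$0$-tree* is a single point. A *$(d+1)$-tree* is a union $S_0\cup S_1$ of two $d$-trees whose *gap*
$$g=\min S_1-\max S_0$$
is positive and is at least $3\max(\operatorname{diam}S_0,\operatorname{diam}S_1)$. Let $d(T)$ be the largest $d$ such that $T$ contains a $d$-tree.

**Lemma 8.** $\operatorname{ord}T\le3d(T)$.

*Proof.* We induct on $d=d(T)$. If $d=0$, then $T$ is a single point. Otherwise, choose a $d$-tree $S_0\subset T$ of least diameter, and a point $b\in S_0$. Take the shells with centre $b$ and unit $1$, and divide each into four equal intervals.

Suppose that a quarter of a shell of length $2^k$ contains a $d$-tree $S\subset T$. Then
$$\operatorname{diam}S_0\le\operatorname{diam}S\le2^{k-2}.$$
The gap between $S_0$ and $S$ is at least $2^k-2^{k-2}=3\cdot2^{k-2}$. So their union is a $(d+1)$-tree, which is impossible.

By induction, $T$ meets each quarter in a set of order at most $3(d-1)$. Applying (1) twice, it meets each shell in a set of order at most $3d-1$. Hence $\operatorname{ord}T\le3d$. ∎

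### A chain on the tree

Fix a $d$-tree $S\subset T$ with $d=d(T)\ge1$. Its *nodes* are the sets with at least two points that occur in its recursive construction. Each node $\nu$ has a left half, a right half and a gap $g_\nu$.

Give each node $\nu$ an independent Poisson clock of rate $1/g_\nu$. When this clock rings and the current state lies in $\nu$, the chain moves to a uniformly chosen point of $\nu$. The chain is reversible for counting measure on $S$. Let $p_\tau$ denote its transition probabilities.

Let $s$ lie in the left half of $\nu$ and $t$ in the right half. Then $g_\nu\le t-s\le\operatorname{diam}\nu$. The $j$-th strict ancestor of $\nu$ has gap at least $3^j\operatorname{diam}\nu$. So, during a time interval of length $t-s$:

- with probability at least $e^{-1/2}$, no clock of a strict ancestor rings;
- independently, with probability at least $1-e^{-1}$, the clock of $\nu$ rings.

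If both events occur, the chain started at $s$ ends uniformly distributed on $\nu$, because the moves of smaller nodes preserve this distribution. Thus
$$p_{t-s}(s,t)\ge\frac{e^{-1/2}(1-e^{-1})}{|\nu|}>\frac1{3|\nu|}.$$
Summing over $s$ in the left half of $\nu$ gives more than $1/6$.

At least half of the points $t\in S$ lie in the right half of at least $d/2$ of the $d$ nodes containing them. For all these points,
$$\sum_{s\in S,\ s<t}p_{t-s}(s,t)>\frac d{12}.\tag{10}$$

### Delaying the mass

To each $s\in S$ attach a path of new states $s_1,\dots,s_K$, and put $s_0=s$. Let the chain jump from $s_i$ to $s_{i-1}$ at rate $K/s$, and from $s_{i-1}$ to $s_i$ at rate $\varepsilon$. The enlarged finite chain is reversible for the measure
$$\mu(s_i)=(\varepsilon s/K)^i .$$
Let $(H_t)$ be its semigroup and $\hat p_t$ its transition probabilities. Put
$$f=\sum_{s\in S}\frac{\mathbf 1_{\{s_K\}}}{\mu(s_K)},\qquad\text{so that}\qquad \|f\|_1=2^d .$$
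By reversibility, $H_tf(x)=\sum_{s\in S}\hat p_t(s_K,x)$ for $x\in S$.

Let $\varepsilon\to0$. In the limit, the chain started at $s_K$ reaches $s$ after a time with mean $s$ and variance $s^2/K$, and then follows the original chain on $S$. Letting $K\to\infty$ next, we obtain
$$\hat p_t(s_K,x)\to p_{t-s}(s,x)\qquad (s<t).$$

By (10), for suitable $K$ and $\varepsilon$ we have $(H_tf)(t)>d/12$ at no fewer than $2^{d-1}$ states $t\in S$. Each of these states has measure $1$. Hence, by Lemma 8,
$$W(T)\ge\frac d{24}\ge\frac{\operatorname{ord}T}{72}.\qquad∎$$
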